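\documentclass[a4paper,10pt]{amsart}

\usepackage{amsmath,amssymb,amsfonts}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\abs}[1]{\lvert#1\rvert}
\newcommand{\norm}[1]{\lVert#1\rVert}
\DeclareMathOperator{\Diff}{Diff}
\DeclareMathOperator{\Mon}{Mon}
\DeclareMathOperator{\Id}{Id}

\title[Shortest paths for the Camassa--Holm metric]{Shortest paths for the Camassa--Holm metric via flows of bounded variation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
  The Camassa--Holm equation is the geodesic equation of the right invariant
  $H^1$ metric on the diffeomorphism group of a one-dimensional domain.
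  Its solutions can break in finite time, and shortest paths have been known
  to exist only locally or in a relaxed sense.
  In this paper, we will prove that any two smooth diffeomorphisms of the circle,
  of a compact interval, or of the line are joined by a smooth shortest path.
  To that end, we will extend the problem to flows of bounded variation,
  following the extension of the square root velocity distance to discontinuous curves.
  A Harnack inequality then shows that a minimiser neither opens jumps nor
  collapses intervals unless its end points force it to.
  On the circle and the interval, we will also obtain Lipschitz bounds for
  minimisers between arbitrary monotone maps, and uniqueness below a fixed distance.
\end{abstract}

\maketitle

\section{Introduction}

Several equations of fluid dynamics describe geodesics on a group of
diffeomorphisms. A central example in one space dimension is the
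Camassa--Holm equation~\cite{CamHol93}
\begin{equation}\label{eq:CH}
  u_t + uu_x + p_x = 0, \qquad p - p_{xx} = u^2 + \tfrac12 u_x^2,
\end{equation}
which belongs to the right invariant $H^1$ metric~\cite{Kou99,Mis98}.
The distance between two diffeomorphisms $\varphi_0$ and $\varphi_1$ in this metric is given by
\begin{equation}\label{eq:dist}
  d(\varphi_0,\varphi_1)^2 = \inf_\varphi \int_0^1\!\!\int (u^2+u_x^2)\,dx\,dt,
  \qquad u = \varphi_t\circ\varphi^{-1},
\end{equation}
where $\varphi$ ranges over the smooth paths from $\varphi_0$ to $\varphi_1$.
Here we will study whether this infimum is attained, that is, whether the
principle of least action holds globally for~\eqref{eq:CH}.

For metrics of order larger than $3/2$, the corresponding Sobolev completions of the group
are complete Hilbert manifolds in which shortest paths exist~\cite{BruVia17}.
The $H^1$ metric lies below this threshold. Smooth solutions of~\eqref{eq:CH}
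can break~\cite{ConEsc98,McK98}, and a path of finite energy can compress
an interval to a point or expand a point to an interval.
For the three-dimensional Euler equations, Shnirelman~\cite{Shn85} has shown
that shortest paths need not exist, which leads to the generalised flows of Brenier~\cite{Bre89}.
On the other hand, if the term $u^2$ is dropped from~\eqref{eq:dist},
then the map $\varphi\mapsto\sqrt{\varphi_x}$ turns the problem into one on a convex
subset of a sphere, where it can be solved explicitly~\cite{Len07}.

The results for the $H^1$ metric itself are either local or concern relaxations.
Constantin and Kolev~\cite{ConKol02,ConKol03} have proved that diffeomorphisms
of the circle that are close in the smooth topology are joined by a shortest path.
Gallou\"et and Vialard~\cite{GalVia18} have shown that smooth solutions are
minimising for a time that depends on second derivatives of a pressure function.
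A relaxation in the spirit of Brenier has been studied in~\cite{GalNatVia20}.
Closest to the present paper is the work of Di~Marino, Natale, Tahraoui, and
Vialard~\cite{DiMetal19}. They identify the completion of the diffeomorphism group of an
interval with the set of all monotone maps, compute the lower semi-continuous envelope of the
variational problem, and obtain relaxed minimisers, which may in principle have jumps.
To our knowledge, it has remained open whether~\eqref{eq:dist} has a
solution for arbitrary smooth end points, and even whether these can be joined by any smooth geodesic.

\medskip

In this paper, we will answer both questions affirmatively for the circle,
the interval, and the line, see Theorem~\ref{th:main}.
The strategy is taken from Grasmair's extension~\cite{Gra22} of the square root velocity
(SRV) distance~\cite{Bru16,Srietal11} to curves of bounded variation.
There, a jump is represented by means of a reparametrisation that is constant on
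an interval. Compactness is obtained by normalising the parametrisation, and
lower semi-continuity from convexity in the densities of the involved measures.
One then shows that an optimal configuration creates no unnecessary singular part~\cite[Lem.~14]{Gra22}.

We will follow these steps for a whole path of monotone maps.
The last one needs a new argument, because the energy is non-local in
the square root variable. Along each particle of a minimiser, this variable solves a
linear second order equation in time. A jump can open and close again only
at a particle where the Dirichlet problem for this equation is degenerate.
We will show that the determinant of the Dirichlet problem satisfies
a Harnack inequality across the particles and therefore never vanishes, see
Proposition~\ref{pr:harnack}. As a consequence, every relaxed minimiser is
pointwise comparable to an SRV geodesic, see Theorem~\ref{th:structure}.
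We also obtain that geodesics are minimising up to a length that
is independent of their regularity, see Theorem~\ref{th:unique}.

Section~\ref{se:smooth} contains the setting for smooth diffeomorphisms.
In Section~\ref{se:BV} we will introduce the relaxed problem and state the results,
which are proved in Sections~\ref{se:exist}--\ref{se:pfsmooth}.

\section{The $H^1$ metric for smooth diffeomorphisms}\label{se:smooth}

\subsection{Energy and geodesics}

Let $I=[0,1]$ be the time interval, and let $X$ be the circle $\R/L\Z$,
the interval $[0,L]$, or the line $\R$. Since $L>0$ is arbitrary, other positive
weights for the two terms in~\eqref{eq:dist} are covered by rescaling.
We denote by $\Diff(X)$ the group of orientation preserving smooth diffeomorphisms of $X$.
On the line we require in addition that $\varphi-\Id$ belongs to $H^\infty(\R) = \bigcap_n H^n(\R)$.

The \emph{energy} $E(\varphi)$ of a smooth path in $\Diff(X)$ is the double integral
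in~\eqref{eq:dist}. A minimiser with given end points is called a \emph{shortest path},
and a critical point a \emph{geodesic}.
Geodesics are the flows of the smooth solutions of~\eqref{eq:CH}, with
$u=p_x=0$ at the boundary in the case of the interval.
By right invariance, it is enough to consider paths from $\Id$ to $\psi = \varphi_1\circ\varphi_0^{-1}$.

\subsection{Square root variables}

Denote the label of a particle by $s$, and let
\[
  q = \sqrt{\varphi_s},\qquad U = \varphi_t,\qquad P = p\circ\varphi,\qquad Q = p_x\circ\varphi.
\]
Then $U_s = 2qq_t$ and $u_x\circ\varphi = 2q_t/q$, and thus
\begin{equation}\label{eq:energy}
  E(\varphi) = \int_I g(t)\,dt \qquad\text{ with }\qquad g(t) = \int (q^2U^2 + 4q_t^2)\,ds.
\end{equation}
With the abbreviations
\[
  V = \tfrac12(U^2-P),\qquad w = q^2U^2+2q_t^2,
\]
the equation~\eqref{eq:CH} becomes
\begin{equation}\label{eq:system}
  U_t = -Q,\qquad q_{tt} = Vq,\qquad P_s = q^2Q,\qquad Q_s = q^2P - w.
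\end{equation}
Neither~\eqref{eq:energy} nor~\eqref{eq:system} requires $q$ to be positive.
This has been used by Lee~\cite{Lee19} for continuing solutions beyond wave breaking;
see~\cite{BreCon07,HolRay07} for earlier Lagrangian formulations of this type.

\section{Generalisation to BV flows}\label{se:BV}

We now allow the end point $\psi$, as well as all intermediate states, to be discontinuous.
The line will be treated by approximation in Section~\ref{se:line}.
Unless it is mentioned explicitly, $X$ is from now on the circle or the interval, and $J=[0,L]$.

\subsection{Monotone maps}

We regard all maps as defined on $\R$. For the circle we use lifts,
which satisfy $\psi(x+L)=\psi(x)+L$. For the interval we use the odd extensions with
$\psi(x+2L) = \psi(x)+2L$; smoothness then refers to the restriction to $J$.
In either case, $\Mon$ denotes the set of non-decreasing maps with this symmetry,
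and $\bar\Gamma$ the subset of locally absolutely continuous ones.
For a smooth diffeomorphism $\psi\in\Mon$, we denote by $d(\psi)^2$ the infimal
energy of smooth paths of such diffeomorphisms from $\Id$ to $\psi$.
The distance in $\Diff(\R/L\Z)$ is obtained by minimising over the lifts $\psi+jL$, $j\in\Z$.

The \emph{filled graph} of $\psi\in\Mon$ is
\[
  G_\psi = \bigl\{(x,y)\in\R^2 : \psi^\ell(x)\le y\le\psi^r(x)\bigr\},
\]
where $\psi^\ell$ and $\psi^r$ are the one-sided limits.
It has a unique parametrisation $(\alpha,\beta)$ with
\begin{equation}\label{eq:alphabeta}
  \alpha(s)+\beta(s) = 2s.
\end{equation}
The functions $\alpha$, $\beta\in\bar\Gamma$ are Lipschitz continuous with $\alpha'+\beta'=2$ almost everywhere.

\subsection{Extension of the distance}

The next definition uses the generalised composition of~\cite[Def.~2]{Gra22}
for the end point condition.

\begin{definition}\label{de:flow}
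  A \emph{generalised flow} is a continuous map $Y\colon I\times\R\to\R$ such that
  $Y(t,\cdot)\in\bar\Gamma$ for all $t$, and
  \[
    y := Y(\cdot,0)\in H^1(I),\qquad q := \sqrt{Y_s}\in H^1\bigl(I;L^2(J)\bigr).
  \]
  Its energy $E(Y)$ is given by~\eqref{eq:energy}, with integration over $J$ and
  $U := Y_t = \dot y+2\int_0^s qq_t$.
  We say that $Y$ \emph{realises} $\psi\in\Mon$, if
  $(Y(0,s),Y(1,s))\in G_\psi$ for all $s$, and we define
  \begin{equation}\label{eq:dhat}
    \hat d(\psi)^2 := \inf\bigl\{E(Y) : Y \text{ realises }\psi\bigr\}.
  \end{equation}
\end{definition}

The curve $(Y(0,\cdot),Y(t,\cdot))$ is the filled graph of a monotone map $\varphi(t)$,
which is the state at time $t$. An interval of labels on which
$Y(0,\cdot)$ is constant, but $Y(t,\cdot)$ is not, represents a jump of $\varphi(t)$.
Note that such jumps are admissible even if $\psi$ is smooth.

For $\sigma\in\bar\Gamma$ we write $Y\circ\sigma$ for the map $(t,s)\mapsto Y(t,\sigma(s))$.
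Its square root variable is $(q\circ\sigma)\sqrt{\sigma'}$. By the change of variables
formula, $Y\circ\sigma$ is a generalised flow with the same energy as $Y$, and it realises the same map.

\begin{theorem}\label{th:relax}
  For every $\psi\in\Mon$, the infimum in~\eqref{eq:dhat} is attained.
  Moreover, $\hat d$ is the lower semi-continuous hull of $d$ with respect to convergence in $L^1(J)$.
\end{theorem}

\begin{proof}
  See Sections~\ref{se:exist} and~\ref{se:pfstructure}.
\end{proof}

For the interval, a result of this kind is contained in~\cite{DiMetal19} in a different
formulation. We include a proof, as we need the minimisers in the form given above.

\subsection{Structure of the minimisers}

The following theorem is the basis for all further results.
It requires no regularity of $\psi$.

\begin{theorem}\label{th:structure}
  Let $Y$ be a minimiser of~\eqref{eq:dhat} for some $\psi\in\Mon$, and let
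  $k := \sqrt{1+1/L}\;\hat d(\psi)$.
  Then $Y=\hat Y\circ\sigma$, where $\sigma\in\bar\Gamma$ and $\hat Y$ is a minimiser with
  $\hat Y(0,\cdot)=\alpha$ and $\hat Y(1,\cdot)=\beta$.
  There exists a constant $C$, depending only on an upper bound for $k$, such that
  \begin{equation}\label{eq:compare}
    \frac1C\Bigl((1-t)\sqrt{\alpha'}+t\sqrt{\beta'}\Bigr)
    \le \sqrt{\hat Y_s(t,\cdot)}
    \le C\Bigl((1-t)\sqrt{\alpha'}+t\sqrt{\beta'}\Bigr)
  \end{equation}
  almost everywhere for all $t\in I$.
  Moreover, $u=\hat Y_t\circ\hat Y^{-1}$ is a locally Lipschitz solution of~\eqref{eq:CH}
  for $0<t<1$, which satisfies $\norm{u(t)}_{H^1(J)}=\hat d(\psi)$ and
  \begin{equation}\label{eq:lip}
    -2k-\frac{2}{1-t}\le u_x(t,\cdot)\le 2k+\frac2t .
  \end{equation}
\end{theorem}

\begin{proof}
  See Section~\ref{se:regular}.
\end{proof}

The bracket in~\eqref{eq:compare} is the SRV geodesic from $\alpha$ to $\beta$.
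In particular, the singular parts of the derivatives of the states satisfy
$C^{-2}t^2D^s\psi\le D^s\varphi(t)\le C^2t^2D^s\psi$.
Thus a minimiser creates no jumps and no Cantor part beyond those of $\psi$.
By~\eqref{eq:lip}, wave breaking cannot occur at interior times.

\subsection{Shortest paths between diffeomorphisms}

We now state our main result.

\begin{theorem}\label{th:main}
  Let $X$ be a circle, a compact interval, or the line. Then any two elements
  of $\Diff(X)$ are joined by a smooth shortest path.

  Moreover, if $X$ is a circle or an interval and $\psi\in\Mon$ is a diffeomorphism
  of class $C^n$, $1\le n\le\infty$, then every minimiser of~\eqref{eq:dhat} has the form
  $Y=\varphi\circ Y(0,\cdot)$, where $\varphi\in C^\infty(I;C^n)$ is a path of diffeomorphisms
  from $\Id$ to $\psi$.
\end{theorem}

\begin{proof}
  See Sections~\ref{se:compactX} and~\ref{se:line}.
\end{proof}

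In particular, the Riemannian exponential map is onto: Every $\psi\in\Diff(X)$
is the time one flow of a solution of~\eqref{eq:CH} that is smooth on all of $I$.

\begin{theorem}\label{th:unique}
  Let $X$ be a circle or an interval. There exists $\delta>0$, depending only on $L$,
  such that the minimiser $\hat Y$ is unique whenever $\hat d(\psi)<\delta$.
  Moreover, every geodesic in $\Diff(X)$ of length less than $\delta$ is the unique
  shortest path between its end points.
\end{theorem}

\begin{proof}
  See Section~\ref{se:unique}.
\end{proof}

On the circle, some bound on the length is necessary. The reflection $x\mapsto -x$ maps a shortest path
from $\Id$ to the rotation by $L/2$ to a second one, which ends in a different lift.

\section{Existence of relaxed minimisers}\label{se:exist}

We start with an estimate for the velocity. Since $\int_J q^2\,ds=L$, we have
$\min_s U^2\le g/L$. In addition, $\abs{(U^2)_s} = 4\abs{qU}\abs{q_t}\le q^2U^2+4q_t^2$. Thus
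\begin{equation}\label{eq:sup}
  \sup_s U(t,s)^2\le (1+1/L)\,g(t).
\end{equation}

\begin{proposition}\label{pr:compact}
  Assume that $\psi_n\to\psi$ in $L^1(J)$ with $\psi_n$, $\psi\in\Mon$, and that $Y^n$ are generalised flows
  of uniformly bounded energy realising $\psi_n$.
  Then $\psi$ is realised by a generalised flow $Y$ with $E(Y)\le\liminf_n E(Y^n)$.
\end{proposition}

\begin{proof}
  We may assume that $E(Y^n)$ converges.
  As in~\cite[Prop.~12]{Gra22}, we first normalise the parametrisation. Let
  $\omega_n(s) = 1+\norm{q^n(\cdot,s)}_{H^1(I)}^2$. Then
  $\int_J\omega_n = 2L+\iint (q^n_t)^2\le ML$ for some $M$ independent of $n$.
  Denote by $\sigma_n\in\bar\Gamma$ the inverse of
  $s\mapsto L\int_0^s\omega_n/\int_J\omega_n$. After replacing $Y^n$ by $Y^n\circ\sigma_n$, we have
  \begin{equation}\label{eq:normal}
    \norm{q^n(\cdot,s)}_{H^1(I)}^2\le M\qquad\text{ for a.e. }s.
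  \end{equation}
  On the circle, we also shift the labels by a multiple of $L$ such that $Y^n(0,0)\in J$.

  By~\eqref{eq:normal} and~\eqref{eq:sup}, the maps $Y^n$ are uniformly Lipschitz in $s$
  and uniformly bounded in $H^1(I)$ for each $s\in J$.
  Thus a subsequence converges uniformly to a map $Y$ with $Y(t,\cdot)\in\bar\Gamma$,
  and $U^n(\cdot,s)\rightharpoonup U(\cdot,s) := Y_t(\cdot,s)$ in $L^2(I)$ for every $s$.
  The densities $\rho^n=(q^n)^2$ converge weakly$^*$ in $L^\infty(I\times J)$ to $\rho=Y_s$,
  and $\rho^n_t\rightharpoonup\rho_t$ in $L^2(I\times J)$.
  Since the monotone functions $\psi_n$ converge at every continuity point of $\psi$, limits of points of $G_{\psi_n}$ belong to $G_\psi$.
  Therefore $(Y(0,s),Y(1,s))\in G_\psi$ for all $s$.

  For every $\phi\in L^2(I\times J)$, the inequality $(2q^n_t-q^n\phi)^2\ge0$ gives
  $4(q^n_t)^2\ge2\rho^n_t\phi-\rho^n\phi^2$. With $\phi=\rho_t/(\rho+\eps)$ we obtain
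  \[
    \liminf_n\iint4(q_t^n)^2\ge\iint\frac{\rho_t^2}{\rho+\eps} = \iint4\bigl(\partial_t\sqrt{\rho+\eps}\bigr)^2.
  \]
  Letting $\eps\to0$, we see that $q=\sqrt\rho\in H^1(I;L^2(J))$ and
  $\iint q_t^2\le\liminf_n\iint(q^n_t)^2$.

  For the other part of the energy, we use that
  \[
    \rho^n(U^n)^2\ge\rho^nU^2+2\rho^nU(U^n-U).
  \]
  The integral of the first term on the right converges to $\iint\rho U^2$.
  By~\eqref{eq:normal}, the sequence $\rho^n(\cdot,s)$ is relatively compact in $C(I)$
  for a.e.~$s$, and thus $\int_I\rho^nU(U^n-U)\,dt\to0$.
  These integrals are uniformly bounded, so that the integral of the second term over $I\times J$ tends to zero.
\end{proof}

Every $\psi\in\Mon$ is realised by the generalised flow
$\cos^2(\pi t/2)\,\alpha+\sin^2(\pi t/2)\,\beta$.
Applying Proposition~\ref{pr:compact} to a minimising sequence, we obtain the first
assertion of Theorem~\ref{th:relax}.

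\section{Regularity of relaxed minimisers}\label{se:regular}

Throughout this section, $Y$ is a minimiser of~\eqref{eq:dhat}, and $k$ is as in Theorem~\ref{th:structure}.
We write $q_0=q(0,\cdot)$ and $q_1=q(1,\cdot)$.

\subsection{The geodesic equation}

\begin{lemma}\label{le:geodesic}
  We have $y\in C^\infty(I)$, $q\in C^\infty(I;L^2(J))$, and $g\equiv E(Y)$.
  There exist $P$, $Q\in C^\infty(I;W^{1,1}_{\mathrm{loc}}(\R))$ such that~\eqref{eq:system} holds. They are given by
  \begin{equation}\label{eq:PQ}
    (P+Q)(s) = \int_s^\infty e^{Y(s)-Y(s')}w\,ds',\qquad
    (P-Q)(s) = \int_{-\infty}^s e^{Y(s')-Y(s)}w\,ds',
  \end{equation}
  where the time variable is suppressed. Moreover,
  \begin{equation}\label{eq:bounds}
    \abs{U}\le k,\qquad\abs{Q}\le P\le2k^2,\qquad\abs{V}\le k^2.
  \end{equation}
\end{lemma}

\begin{proof}
  Consider the Hilbert manifold
  \[
    \mathcal{M} = \bigl\{(y,q)\in\R\times L^2(J) : \norm{q}_{L^2}^2=L\bigr\},
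  \]
  with the additional constraint $y=0$ for the interval. Here $q$ may change sign.
  With $U=\dot y+2\int_0^sq\dot q$, the expression $g$ in~\eqref{eq:energy} is a quadratic form in
  $(\dot y,\dot q)$ that depends polynomially on $q$. By~\eqref{eq:sup}, it is uniformly
  equivalent to the square of the Hilbert norm on the tangent spaces.

  Replacing $q$ by $\abs{q}$ turns any $H^1$ path in $\mathcal{M}$ into a generalised flow
  of the same energy. Hence $(y,q)$ minimises the energy among all $H^1$ paths in $\mathcal{M}$ with the same end points.
  In a chart, the integrated Euler--Lagrange equation shows that the momentum is absolutely continuous.
  Since the metric is smooth and boundedly invertible, it follows by iteration that the path is smooth.
  It is thus a geodesic of $\mathcal{M}$, and $g$ is constant.

  Fix $t$, let $(\eta,h)$ be a tangent vector at $(y,q)(t)$, and let $Z=\eta+2\int_0^sqh$.
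  The Euler--Lagrange equation reads
  \[
    \int_J\bigl(qhU^2-(q^2U)_tZ-4q_{tt}h\bigr)\,ds=0.
  \]
  We have $(q^2U)_t=q^2U_t+UU_s$ and $-\int_JUU_sZ=\int_JqhU^2$. Therefore
  \begin{equation}\label{eq:EL}
    \int_J\bigl(2qhU^2-q^2U_tZ-4q_{tt}h\bigr)\,ds=0.
  \end{equation}
  Let $Q:=-U_t$, and let $P$ be a primitive of $q^2Q$.
  On the circle, the choice $(\eta,h)=(1,0)$ shows that $P$ is periodic.
  On the interval, $Z$ vanishes at $0$ and $L$.
  In both cases we can integrate by parts in~\eqref{eq:EL} and obtain
  \[
    \int_J\bigl(2q(U^2-P)-4q_{tt}\bigr)h\,ds=0\qquad\text{ for all }h\perp q.
  \]
  Thus $q_{tt}=\frac12(U^2-P)q$ for a unique choice of the additive constant in $P$, and this constant is smooth in $t$.
  Finally, $Q_s=-2q_t^2-2qq_{tt}=q^2P-w$.

  On the interval, $U$ and $Q$ are odd, and $q$ and $P$ are even.
  In both cases all these functions are $2L$-periodic, and
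  $(P\pm Q)_s=\pm Y_s(P\pm Q)\mp w$ on $\R$.
  The only bounded solutions of these two equations are those in~\eqref{eq:PQ}.
  Over an interval of length $2L$, the map $Y$ increases by $2L$, and the integral of $w\ge0$ is at most $2E(Y)$. Hence
  \[
    0\le P\pm Q\le\frac{2E(Y)}{1-e^{-2L}}\le2k^2.
  \]
  Together with~\eqref{eq:sup}, this implies~\eqref{eq:bounds}.
\end{proof}

\subsection{A Harnack inequality}

For $V\in C(I)$, denote by $a$ and $b$ the solutions of $f_{tt}=Vf$ with
\[
  a(1)=0,\quad a_t(1)=-1,\qquad\text{ and }\qquad b(0)=0,\quad b_t(0)=1.
\]
Their Wronskian is
\[
  D := ab_t-a_tb = a(0) = b(1).
\]
The Dirichlet problem for this equation is uniquely solvable, if and only if $D\ne0$.
If $f$ is any solution, then the constancy of Wronskians gives
\begin{equation}\label{eq:wronski}
  fb_t-f_tb=f(0),\qquad f_ta-fa_t=f(1),\qquad Df=f(0)a+f(1)b.
\end{equation}

The functions $a$ and $b$ solve Volterra equations. Therefore they, and with them $D$, depend smoothly on $V$
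as maps from $C^j(I)$ to $C^{j+2}(I)$, $j\ge0$, with all derivatives bounded on bounded sets.
The variation $\tilde b$ of $b$ in direction $\tilde V$ satisfies
$(\tilde b_ta-\tilde ba_t)_t=\tilde Vab$ and has zero initial values. Thus the derivative of $D$ in direction $\tilde V$ is
\begin{equation}\label{eq:dD}
  \tilde b(1)=\int_I\tilde Vab\,dt.
\end{equation}

\begin{lemma}\label{le:sturm}
  Assume that $\abs{V}\le k^2$ and that $f_{tt}=Vf$ has a non-trivial solution $f\ge0$ on $I$.
  Then $f$, $a$, and $b$ are positive on $(0,1)$, and
  \begin{equation}\label{eq:riccati}
    -k-\frac1{1-t}\le\frac{f_t}{f}\le k+\frac1t.
  \end{equation}
  Moreover,
  \begin{equation}\label{eq:ab}
    De^{-k}t\le b(t)\le e^kt,\qquad De^{-k}(1-t)\le a(t)\le e^k(1-t),
  \end{equation}
  and $b(t_0)\ge t_0/2$ for $t_0:=1/(2+k)$.
\end{lemma}

\begin{proof}
  An interior zero of $f$ would be a double zero, which is impossible.
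  If $b$ had a first zero $t_1\in(0,1)$, then $f(0)=f(t_1)b_t(t_1)<0$ by~\eqref{eq:wronski}.
  Thus $b>0$ on $(0,1)$, and by symmetry $a>0$.

  The quotient $r=f_t/f$ satisfies $r_t\le k^2-r^2$. For every $\eps>0$, the function
  $k+1/(t-\eps)$ satisfies the opposite inequality on $(\eps,1)$ and tends to $+\infty$ at $\eps$.
  This gives the upper bound in~\eqref{eq:riccati}, and time reversal gives the lower bound.
  Applied to $b$, the upper bound shows that $b(t)e^{-kt}/t$ is non-increasing. Its limits at $0$ and $1$
  are $1$ and $De^{-k}$. This proves~\eqref{eq:ab} for $b$, and the argument for $a$ is the same.
  Finally, since $kt_0\le1$,
  \[
    b(t_0)=t_0+\int_0^{t_0}(t_0-t)Vb\,dt\ge t_0-\frac{k^2e^{kt_0}t_0^3}{6}\ge\frac{t_0}2.\qedhere
  \]
\end{proof}

We now apply this to the potentials $V(\cdot,s)$ of Lemma~\ref{le:geodesic} and denote the resulting
functions by $a(t,s)$, $b(t,s)$, and $D(s)$.
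For a.e.~$s$, the function $q(\cdot,s)$ is a non-negative solution of $f_{tt}=V(\cdot,s)f$.
Thus it either vanishes identically, or Lemma~\ref{le:sturm} applies. In both cases
\begin{equation}\label{eq:Dq}
  Dq=q_0a+q_1b.
\end{equation}

The computation in the next proof plays the role of the conservation of the momentum $u-u_{xx}$.
For geodesics that are already known to be regular, this conservation law has been used for
transferring smoothness from the end point to the initial velocity, see~\cite{ConKol03,Hes22}.
The version below does not involve any derivative of $q$ with respect to $s$.

\begin{proposition}\label{pr:harnack}
  The function $D$ is locally absolutely continuous, and
  \begin{equation}\label{eq:harnack}
    \abs{D'(s)}\le\frac12\abs{D(s)}\int_I\abs{U}q^2\,dt\qquad\text{ for a.e. }s.
  \end{equation}
  Moreover, we have for all $s$ that
  \begin{equation}\label{eq:Dlower}
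    D(s)\ge c(k):=\frac{e^{-k(1+2k)/2}}{2(2+k)\sqrt{1+2k}}.
  \end{equation}
\end{proposition}

\begin{proof}
  From~\eqref{eq:system} and $U_s=2qq_t$ we obtain
  \begin{equation}\label{eq:Vs}
    V_s=2Uqq_t+\tfrac12q^2U_t.
  \end{equation}
  Since $q\in H^2(I;L^2(J))$, the norm of the right hand side in $C(I)$ is locally integrable in $s$.
  Thus $s\mapsto V(\cdot,s)\in C(I)$ is locally absolutely continuous with derivative~\eqref{eq:Vs}, and
  $D$ is locally absolutely continuous as well.
  The product $ab$ vanishes at $t=0$ and $t=1$. Using~\eqref{eq:dD}, an integration by parts, and~\eqref{eq:wronski}, we find for a.e.~$s$ that
  \[
    \begin{aligned}
      D' &= \int_I\bigl(2Uqq_t+\tfrac12q^2U_t\bigr)ab\,dt
      = \int_IU\bigl(qq_tab-\tfrac12q^2(ab)_t\bigr)\,dt\\
      &= \frac12\int_IUq\bigl(b(q_ta-qa_t)-a(qb_t-q_tb)\bigr)\,dt
      = \frac12\int_IUq\,(q_1b-q_0a)\,dt.
    \end{aligned}
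  \]
  If $q(\cdot,s)\equiv0$, then $D'(s)=0$. Otherwise $a$, $b\ge0$ by Lemma~\ref{le:sturm}, and thus
  \[
    \abs{q_1b-q_0a}\le q_1b+q_0a=Dq
  \]
  by~\eqref{eq:Dq}. This proves~\eqref{eq:harnack}.

  Now fix $s$ and choose an interval $K\ni s$ whose image under $Y(1,\cdot)$ has length one.
  Since $\abs{U}\le k$, we have
  \[
    \int_Kq_1^2\,ds'=1\qquad\text{ and }\qquad\int_Kq(t,s')^2\,ds'\le1+2k\quad\text{ for all }t.
  \]
  By~\eqref{eq:Dq} and Lemma~\ref{le:sturm}, we have $Dq(t_0,\cdot)\ge q_1t_0/2$ almost everywhere. Taking norms in $L^2(K)$ gives
  \[
    \max_KD\ge\frac{t_0}{2\sqrt{1+2k}}.
  \]
  Moreover $\frac12\int_K\int_I\abs{U}q^2\le k(1+2k)/2$.
  Thus~\eqref{eq:harnack} and Gronwall's lemma imply~\eqref{eq:Dlower}.
\end{proof}

\subsection{Proofs of Theorems~\ref{th:structure} and~\ref{th:relax}}\label{se:pfstructure}

\begin{proof}[Proof of Theorem~\ref{th:structure}]
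  By Proposition~\ref{pr:harnack}, we may divide~\eqref{eq:Dq} by $D$. With~\eqref{eq:ab} we obtain
  \begin{equation}\label{eq:qcompare}
    e^{-k}\bigl((1-t)q_0+tq_1\bigr)\le q(t,\cdot)\le\frac{e^k}{c(k)}\bigl((1-t)q_0+tq_1\bigr).
  \end{equation}
  Since $a_t$ and $b_t$ are bounded in terms of $k$, we also have $\abs{q_t}\le C(q_0+q_1)$.

  Let $\sigma=(Y(0,\cdot)+Y(1,\cdot))/2\in\bar\Gamma$. As $Y$ realises $\psi$, it follows
  from~\eqref{eq:alphabeta} that $Y(0,\cdot)=\alpha\circ\sigma$ and $Y(1,\cdot)=\beta\circ\sigma$.
  Moreover $\sigma'=(q_0^2+q_1^2)/2$, and thus $\abs{Y_s}+\abs{V_s}\le C\sigma'$ by~\eqref{eq:Vs}.
  Hence $Y=\hat Y\circ\sigma$ and $V=\hat V\circ\sigma$ with continuous functions
  $\hat Y$ and $\hat V$ that are Lipschitz in $s$.
  Denote by $\hat a$, $\hat b$, $\hat D$ the functions belonging to $\hat V$, and let
  \[
    \hat q=\bigl(\sqrt{\alpha'}\,\hat a+\sqrt{\beta'}\,\hat b\bigr)/\hat D\in H^1\bigl(I;L^2(J)\bigr).
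  \]
  By~\eqref{eq:Dq} and the chain rule, $q=(\hat q\circ\sigma)\sqrt{\sigma'}$.
  A change of variables now shows that $\hat q\ge0$ and $\hat Y_s=\hat q^2$.
  Therefore $\hat Y$ is a generalised flow with $E(\hat Y)=E(Y)$, and it is a minimiser with
  end points $\alpha$ and $\beta$. For this minimiser, \eqref{eq:qcompare} is precisely~\eqref{eq:compare}.

  We may now assume that $Y=\hat Y$. Since $\alpha'+\beta'=2$, the map
  $(t,s)\mapsto(t,Y(t,s))$ is locally bi-Lipschitz on $(0,1)\times\R$, and $U$ is Lipschitz.
  Thus $u=U\circ Y^{-1}$ is locally Lipschitz, and $u_x\circ Y=2q_t/q$.
  With $p=P\circ Y^{-1}$, the equations~\eqref{eq:system} give $p_x\circ Y=Q$ and then~\eqref{eq:CH}.
  Finally, $\norm{u(t)}_{H^1(J)}^2=g(t)=E(Y)$, and~\eqref{eq:lip} follows from~\eqref{eq:riccati}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:relax}]
  It remains to identify the lower semi-continuous hull.
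  Smooth paths are generalised flows. Thus Proposition~\ref{pr:compact} shows that
  $\hat d(\psi)\le\liminf_nd(\psi_n)$ whenever diffeomorphisms $\psi_n$ converge to $\psi$ in $L^1(J)$.

  Conversely, let $\hat Y$ and $u$ be as in Theorem~\ref{th:structure}, and let $0<\eps<1/2$.
  Mollify $u$ in $t$ and $x$ with an even kernel of radius less than $\eps$. This preserves the symmetry, and the $H^1$ norm
  at times in $[\eps,1-\eps]$ remains bounded by $\hat d(\psi)$.
  Since $u$ is locally Lipschitz, the flows of the mollified fields from time $\eps$ to time $1-\eps$
  converge uniformly to
  \[
    \psi_\eps=\hat Y(1-\eps,\cdot)\circ\hat Y(\eps,\cdot)^{-1}.
  \]
  Thus $\psi_\eps$ is a uniform limit of diffeomorphisms with $d\le\hat d(\psi)$.
  As $\eps\to0$, the parametrisation $(\hat Y(\eps,\cdot),\hat Y(1-\eps,\cdot))$ of its graph
  converges uniformly to $(\alpha,\beta)$, and hence $\psi_\eps\to\psi$ in $L^1(J)$.
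\end{proof}

\section{Shortest paths in $\Diff(X)$}\label{se:pfsmooth}

\subsection{Proof of Theorem~\ref{th:main} for the circle and the interval}\label{se:compactX}

Let $\psi$ be a diffeomorphism of class $C^n$, and let $Y=\hat Y\circ\sigma$ be a minimiser.
Since $\alpha$ is the inverse of $(\Id+\psi)/2$, the map $\varphi:=\hat Y\circ\alpha^{-1}$ is a minimiser with
$\varphi(0,\cdot)=\Id$, $\varphi(1,\cdot)=\psi$, and $Y=\varphi\circ Y(0,\cdot)$.
We apply the results of Section~\ref{se:regular} to $\varphi$.
Then $q_0=1$ and $q_1=\lambda:=\sqrt{\psi'}$, and $q$ is bounded away from zero by~\eqref{eq:qcompare}.

The idea is now to read~\eqref{eq:system} as an ordinary differential equation in the label $s$.
Fix $j\ge0$. For $z=(U,P,Q)\in C^j(I)^3$ and $\lambda\in\R$, let $a$, $b$, $D$ belong to the potential $\frac12(U^2-P)$.
If $D\neq0$, we define
\[
  S(z,\lambda)=\frac{a+\lambda b}{D}\in C^{j+2}(I)
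\]
and, with $f=S(z,\lambda)$,
\[
  F(z,\lambda)=\bigl(2ff_t,\ f^2Q,\ f^2(P-U^2)-2f_t^2\bigr)\in C^j(I)^3.
\]
The maps $S$ and $F$ are smooth on the open set where $D\ne0$.

By Lemma~\ref{le:geodesic}, all time derivatives of $U$, $P$, and $Q$ are jointly continuous.
Thus $z(s)=(U,P,Q)(\cdot,s)$ is a continuous curve in $C^j(I)^3$, along which $D\ge c(k)$ by Proposition~\ref{pr:harnack}.
By~\eqref{eq:Dq} and~\eqref{eq:system}, we have $q(\cdot,s)=S(z(s),\lambda(s))$ for a.e.~$s$, and
\begin{equation}\label{eq:ODE}
  z'(s)=F\bigl(z(s),\lambda(s)\bigr)
\end{equation}
holds in integrated form. On the interval, we consider this equation only on $J$.
Since $\lambda$ is of class $C^{n-1}$, it follows by induction that $z$ is of class $C^n$.
As $j$ was arbitrary, $\varphi=\Id+\int_0^tU$ belongs to $C^\infty(I;C^n)$.
Because $\varphi_s=q^2>0$, it is a path of diffeomorphisms.

If $n=\infty$, then $\varphi$ is a smooth path with $E(\varphi)=\hat d(\psi)^2\le d(\psi)^2$, so that
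the infimum defining $d(\psi)$ is attained. This completes the proof for the interval.
For the circle, \eqref{eq:sup} implies that
\begin{equation}\label{eq:lifts}
  \norm{\psi-\Id}_\infty\le\sqrt{1+1/L}\;d(\psi).
\end{equation}
Thus $d(\psi+jL)\to\infty$ as $\abs{j}\to\infty$, and the minimum over the lifts is attained as well.
\qed

\subsection{Proof of Theorem~\ref{th:main} for the line}\label{se:line}

Let $\psi\in\Diff(\R)$ and $m=d(\Id,\psi)^2$. This is finite, since the linear path is admissible.
Choose $\chi\in C_c^\infty((-1,1);[0,1])$ with $\chi=1$ near $0$, and let
\[
  \psi_R=\Id+\chi(\cdot/R)(\psi-\Id).
\]
For large $R$, the same cut-off turns any given smooth path from $\Id$ to $\psi$ into a path
in $\Diff([-R,R])$ from $\Id$ to $\psi_R$, and the energies converge as $R\to\infty$.
Hence the shortest paths $\varphi^R$ from $\Id$ to $\psi_R$ in $\Diff([-R,R])$, which exist by
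Section~\ref{se:compactX}, satisfy $\limsup_RE(\varphi^R)\le m$.

The constants $k$ belonging to $\varphi^R$ are bounded, and $\psi_R'$ is uniformly bounded from above and below.
By~\eqref{eq:bounds}, \eqref{eq:Dlower}, and~\eqref{eq:qcompare}, the functions $U^R$, $P^R$, $Q^R$, $q^R$, $q^R_t$, and $q^R_{tt}$ are thus
uniformly bounded, and $q^R$ and $D^R$ are uniformly positive. In particular,
the kernels in~\eqref{eq:PQ} are bounded by $e^{-c\abs{s-s'}}$ with some fixed $c>0$.
It follows from~\eqref{eq:system} and from differentiating~\eqref{eq:PQ} in time that $U^R$, $P^R$, and $Q^R$ are
uniformly Lipschitz in $(t,s)$.

A subsequence therefore converges locally uniformly to some $z=(U,P,Q)$.
Along it, $q^R$ and its first two time derivatives converge to those of $q=S(z,\lambda)$, where $\lambda=\sqrt{\psi'}$,
and $\varphi^R$ converges to $\varphi=\Id+\int_0^tU$.
The limit joins $\Id$ to $\psi$, satisfies $\varphi_s=q^2$, \eqref{eq:system}, \eqref{eq:PQ}, and~\eqref{eq:ODE} with $j=0$, and
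inherits all the bounds above. By Fatou's lemma, $g(t)\le m$ for every $t$.

It remains to prove that $\varphi$ is a smooth path in $\Diff(\R)$.
The bound on $g$ shows that $U$ and $q_t$ are bounded in $L^2(\R)$, uniformly in $t$.
By~\eqref{eq:PQ} and Young's inequality, the same holds for $P$ and $Q$, and thus for
$U_t=-Q$ and $q_{tt}=Vq$. Consequently $\sup_t\abs{U}$ and $\sup_t\abs{q_t}$ belong to $L^2(\R)$,
and $\sup_tw\in L^1(\R)$. Using~\eqref{eq:PQ} once more, we obtain that
$z\in L^2(\R;C(I)^3)$.

All derivatives of $F$ are bounded along the curve $(z,\lambda)$, and $F(0,1)=0$. Thus
$\norm{F(z,\lambda)}\le C(\norm{z}+\abs{\lambda-1})$. Since $\lambda-1\in H^\infty(\R)$,
it follows from~\eqref{eq:ODE} that $z'$ is bounded and square integrable.
Differentiating~\eqref{eq:ODE} repeatedly, we obtain the same for all higher derivatives of $z$.
Hence $U\in C(I;H^\infty(\R))$, and $\varphi$ is a $C^1$ path in $\Diff(\R)$.
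Its velocity $u\in C(I;H^\infty(\R))$ solves~\eqref{eq:CH}, and this equation shows that $u$, and hence $\varphi$, is smooth in time.
Since $E(\varphi)\le m$, it is a shortest path.
\qed

\subsection{Proof of Theorem~\ref{th:unique}}\label{se:unique}

Write $\gamma=(y,q)$ for a path in the manifold $\mathcal{M}$ from the proof of Lemma~\ref{le:geodesic}.
If it satisfies~\eqref{eq:system} and~\eqref{eq:PQ}, then
\[
  \ddot\gamma=B(\gamma,\dot\gamma):=\bigl(-Q|_{s=0},\ \tfrac12(U^2-P)q\bigr)\quad\text{ in }\R\times L^2(J).
\]
Here $U=\dot y+2\int_0^sq\dot q$, and $P$ and $Q$ are computed from~\eqref{eq:PQ} with $Y(s)-Y(s')=\int_{s'}^sq^2$.
These formulas show that $B$ is quadratic in $\dot\gamma$, with coefficients that are independent of $y$,
and bounded and Lipschitz continuous in $q$ on the sphere $\norm{q}_{L^2}^2=L$.

Let $\gamma$ and $\tilde\gamma$ be two such paths with the same end points and with $g\le\delta^2$.
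Their velocities are bounded by $C\delta$, where $C$ denotes constants depending only on $L$.
The difference $\Delta=\gamma-\tilde\gamma$ vanishes at $t=0$ and $t=1$. Thus
$\norm{\Delta}_\infty\le\norm{\dot\Delta}_\infty\le\norm{\ddot\Delta}_\infty$, and
\[
  \norm{\ddot\Delta}_\infty\le C\bigl(\delta^2\norm{\Delta}_\infty+\delta\norm{\dot\Delta}_\infty\bigr)
  \le C(\delta^2+\delta)\norm{\ddot\Delta}_\infty.
\]
For sufficiently small $\delta$, this implies that $\gamma=\tilde\gamma$.

Any two minimisers $\hat Y$ as in Theorem~\ref{th:structure} have the same end points $\alpha$ and $\beta$.
This proves the first assertion.
Now let $\varphi$ be a geodesic from $\Id$ to $\psi$ of length less than $\delta$.
Then $\hat d(\psi)<\delta$, and $\varphi\circ\alpha$ solves~\eqref{eq:system} and~\eqref{eq:PQ} with the end points $\alpha$ and $\beta$.
Therefore $\varphi\circ\alpha=\hat Y$, and $\varphi$ is the unique minimiser among the paths from $\Id$ to $\psi$.
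On the circle, we choose $\delta$ so small that also $2\delta\sqrt{1+1/L}<L$.
By~\eqref{eq:lifts}, no other lift of the end point can then be reached by a path of length less than $\delta$.
\qed

\begin{thebibliography}{99}

\bibitem{Bre89} Y.~Brenier.
The least action principle and the related concept of generalized flows for incompressible perfect fluids.
\emph{J. Amer. Math. Soc.}, 2:225--255, 1989.

\bibitem{BreCon07} A.~Bressan and A.~Constantin.
Global conservative solutions of the Camassa--Holm equation.
\emph{Arch. Ration. Mech. Anal.}, 183:215--239, 2007.

\bibitem{Bru16} M.~Bruveris.
Optimal reparametrizations in the square root velocity framework.
\emph{SIAM J. Math. Anal.}, 48:4335--4354, 2016.

\bibitem{BruVia17} M.~Bruveris and F.-X.~Vialard.
On completeness of groups of diffeomorphisms.
\emph{J. Eur. Math. Soc.}, 19:1507--1544, 2017.

\bibitem{CamHol93} R.~Camassa and D.~D.~Holm.
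An integrable shallow water equation with peaked solitons.
\emph{Phys. Rev. Lett.}, 71:1661--1664, 1993.

\bibitem{ConEsc98} A.~Constantin and J.~Escher.
Wave breaking for nonlinear nonlocal shallow water equations.
\emph{Acta Math.}, 181:229--243, 1998.

\bibitem{ConKol02} A.~Constantin and B.~Kolev.
On the geometric approach to the motion of inertial mechanical systems.
\emph{J. Phys. A}, 35:R51--R79, 2002.

\bibitem{ConKol03} A.~Constantin and B.~Kolev.
Geodesic flow on the diffeomorphism group of the circle.
\emph{Comment. Math. Helv.}, 78:787--804, 2003.

\bibitem{DiMetal19} S.~Di~Marino, A.~Natale, R.~Tahraoui, and F.-X.~Vialard.
Metric completion of $\Diff([0,1])$ with the $H^1$ right-invariant metric.
Preprint, arXiv:1906.09139, 2019.

\bibitem{GalNatVia20} T.~Gallou\"et, A.~Natale, and F.-X.~Vialard.
Generalized compressible flows and solutions of the $H(\mathrm{div})$ geodesic problem.
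\emph{Arch. Ration. Mech. Anal.}, 235:1707--1762, 2020.

\bibitem{GalVia18} T.~Gallou\"et and F.-X.~Vialard.
The Camassa--Holm equation as an incompressible Euler equation: a geometric point of view.
\emph{J. Differential Equations}, 264:4199--4234, 2018.

\bibitem{Gra22} M.~Grasmair.
A square root velocity framework for curves of bounded variation.
Preprint, arXiv:2203.06633, 2022.

\bibitem{Hes22} P.~Heslin.
Two-point boundary value problems on diffeomorphism groups.
\emph{J. Geom. Anal.}, 32, 2022.

\bibitem{HolRay07} H.~Holden and X.~Raynaud.
Global conservative solutions of the Camassa--Holm equation---a Lagrangian point of view.
\emph{Comm. Partial Differential Equations}, 32:1511--1549, 2007.

\bibitem{Kou99} S.~Kouranbaeva.
The Camassa--Holm equation as a geodesic flow on the diffeomorphism group.
\emph{J. Math. Phys.}, 40:857--868, 1999.

\bibitem{Lee19} J.~M.~Lee.
Geometric approach on the global conservative solutions of the Camassa--Holm equation.
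\emph{J. Geom. Phys.}, 142:137--150, 2019.

\bibitem{Len07} J.~Lenells.
The Hunter--Saxton equation describes the geodesic flow on a sphere.
\emph{J. Geom. Phys.}, 57:2049--2064, 2007.

\bibitem{McK98} H.~P.~McKean.
Breakdown of a shallow water equation.
\emph{Asian J. Math.}, 2:867--874, 1998.

\bibitem{Mis98} G.~Misio{\l}ek.
A shallow water equation as a geodesic flow on the Bott--Virasoro group.
\emph{J. Geom. Phys.}, 24:203--208, 1998.

\bibitem{Shn85} A.~I.~Shnirelman.
The geometry of the group of diffeomorphisms and the dynamics of an ideal incompressible fluid.
\emph{Mat. Sb.}, 128:82--109, 1985.

\bibitem{Srietal11} A.~Srivastava, E.~Klassen, S.~H.~Joshi, and I.~H.~Jermyn.
Shape analysis of elastic curves in Euclidean spaces.
\emph{IEEE Trans. Pattern Anal. Mach. Intell.}, 33:1415--1428, 2011.

\end{thebibliography}

\end{document}
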